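# D-finite orthant walks have a finite group, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A small-step walk model in the quarter plane has a D-finite generating function exactly when its group is finite. We prove that D-finiteness forces a finite group in every dimension, for all nondegenerate models with arbitrary positive weights. For these models this confirms a conjecture on octant walks and answers a question of Kauers and Wang. We also settle a problem of Lin, Wang and Zhao on Gessel and Gouyou-Beauchamps walks.

## 1. Introduction

Lin, Wang and Zhao [LWZ] showed that certain pattern-avoiding ballot permutations are counted by Gessel and Gouyou-Beauchamps walks. They ended by asking about the nature of the associated generating functions. This is an instance of the central question about walks in orthants: which models have algebraic or D-finite generating functions?

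Fix $d\ge2$, a step set $\mathcal S\subseteq\{-1,0,1\}^d$, real weights $w_s>0$ for $s\in\mathcal S$, and a starting point $u\in\mathbb N^d$. The weight of a walk is the product of the weights of its steps. Let $q_n(v)$ be the total weight of the $n$-step walks from $u$ to $v$ that stay in $\mathbb N^d$, and put
$$Q(x;t)=\sum_{n,v}q_n(v)\,x^vt^n .$$
A series or analytic function is *D-finite* if its partial derivatives of all orders span a finite-dimensional space over the rational functions.

For each $i$, write
$$S(x)=\sum_{s\in\mathcal S}w_sx^s=A_ix_i+B_i+C_i/x_i ,$$
where $A_i,B_i,C_i$ do not involve $x_i$. The *group of the walk* $G$ is generated by the birational involutions $\sigma_i$ that replace $x_i$ by $C_i/(A_ix_i)$ and fix the other variables.

### Previous results

For $d=2$ and $u=0$, a nontrivial model is D-finite if and only if $G$ is finite. In the unweighted case, sufficiency is due to Bousquet-Mélou and Mishna [BMM] and Bostan and Kauers [BK]. Necessity is due to Kurkova and Raschel [KR] and Bostan, Raschel and Salvy [BRS], with five singular models treated in [MR, MM]. The weighted case is due to Dreyfus, Elvey Price and Raschel [DER]; see also Hardouin [Ha].

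For $d=3$, experiments suggest that a finite group is not sufficient [BBKM, BKY]. The same papers conjecture that it is necessary. Kauers and Wang [KW] proved that 10,905,833 of the 10,908,263 three-dimensional unweighted models have an infinite group. They asked whether any of these is nevertheless D-finite. Non-D-finiteness was known for models that reduce to the quadrant [DHW] and for certain models with a product structure [BPRT]. Recent work in general dimension [GHR, EHR] concerns the structure of $G$.

The planar methods do not extend directly. They use either an elliptic curve or the irrationality of a critical exponent. In higher dimension that exponent depends on a Dirichlet eigenvalue of a spherical simplex, whose arithmetic nature is generally unknown.

### The new result

We make two nondegeneracy assumptions.

* **(H1)** $\mathcal S$ is not contained in a half-space $\{y:a\cdot y\ge0\}$ with $a\ne0$.
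* **(H2)** Some walk in $\mathbb N^d$ leads from $u$ to a point $v$ with $v_i>u_i$ for all $i$.

The first is the standard nonsingularity hypothesis. For $u=0$, the second says that some walk leaves the boundary of the orthant. It excludes, for example, models in which no first step is possible and $Q=1$.

**Theorem 1.** *Assume (H1) and (H2). If $G$ is infinite, then $Q(x;t)$ is not D-finite.*

In particular, each of the 10,905,833 models above is non-D-finite, unless possibly its steps lie in a half-space or its walks never leave the boundary.

**Example.** The $d$-dimensional analogue of Gessel's model has
$$S=\sum_{k=1}^d\left(x_1\cdots x_k+\frac1{x_1\cdots x_k}\right).$$
For $d=2$ and $u=0$, the series $Q$ is algebraic [BK]. For $d\ge3$, the differential of $\sigma_{d-2}\sigma_d$ at the fixed point $(1,\dots,1)$ has an eigenvalue $\lambda$ with $\lambda+\lambda^{-1}=-2/3$. This is not a root of unity, so $Q$ is not D-finite for any starting point.

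Theorem 1 concerns the complete series. We make no claim about specializations such as $Q(0;t)$, about models violating (H1) or (H2), or about the converse.

### Outline

We study the probability that the walk never leaves the orthant, as a function of its drift. The use of such probabilities in enumeration goes back to Gessel [Ge]. After normalization, this function is positive on a chamber and odd across its walls (Section 3). If it is D-finite, its differential equations are therefore $G$-invariant (Section 4). We deduce that the linearization of $G$ at the zero-drift point is finite (Section 5). We then show that the kernel of the linearization preserves the walls (Section 6) and is finite (Section 7). Section 8 answers the question of [LWZ].

## 2. The chamber

Assume (H1). On $X=(0,\infty)^d$, put
$$\xi_i=\log x_i,\qquad m_i=\frac{\partial S}{\partial \xi_i}=A_ix_i-\frac{C_i}{x_i},\qquad \Omega=d\xi_1\wedge\dots\wedge d\xi_d .$$
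As a function of $\xi$, $S$ has positive definite Hessian and grows exponentially in every direction. Hence $m=(m_1,\dots,m_d)$ is an analytic diffeomorphism $X\to\mathbb R^d$. Unless stated otherwise, balls, cones and segments in $X$ refer to the coordinates $m$.

The origin $p=m^{-1}(0)$ is the minimum point of $S$. Along a ray $m=\lambda a$, $\lambda>0$, we have
$$dS/d\lambda=\lambda\,a^{T}(\operatorname{Hess}S)^{-1}a>0.$$
So for $c>S(p)$ the set $U=\{S<c\}$ is bounded and star-shaped, and its boundary is transversal to rays. It shrinks to $p$ as $c\downarrow S(p)$.

Define the *chamber*, the *mirrors* and the *facets* by
$$\mathcal C=\{m_j>0\text{ for all }j\},\qquad M_i=\{m_i=0\},\qquad \mathcal C_i=M_i\cap\{m_j>0\text{ for }j\ne i\}.$$
Each $\sigma_i$ is an analytic automorphism of $X$ with fixed set $M_i$, and
$$S\circ\sigma_i=S,\qquad m_i\circ\sigma_i=-m_i,\qquad \sigma_i^*\Omega=-\Omega .$$
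Thus $G$ preserves $U$ and fixes $p$. Let $H$ be the image and $N$ the kernel of the homomorphism $g\mapsto dg_p$. For the inner product given by the Hessian at $p$, the map $(d\sigma_i)_p$ is the orthogonal reflection with root $e_i=\partial/\partial\xi_i$. So $H$ is the reflection group studied in [BPRT, GHR, EHR].

**Definition.** A *chamber function* is a positive, bounded, analytic function $F$ on $\mathcal C\cap U$, for some $c>S(p)$, with the following property. For each $i$, it extends analytically to a neighbourhood of every point of $\mathcal C_i\cap U$, and there $F\circ\sigma_i=-F$.

Odd reflection then extends $F$ to an analytic function $F_i$ on the open set
$$U_i=\{x\in U:\ m_j(x)>0\text{ and }m_j(\sigma_ix)>0\text{ for all }j\neq i\}.$$
The function $F_i$ has the same sign as $m_i$.

**Theorem 2.** *Under (H1), if a D-finite chamber function exists, then $G$ is finite.*

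## 3. The survival probability

In this section we deduce Theorem 1 from Theorem 2.

**Lemma 3.** *Let $\Phi(y,z)$ be analytic and D-finite, where $z$ is a single variable, and let $\rho(y)$ be rational. Then $\Phi(y,\rho(y))$ is D-finite on any open set where it is defined.*

*Proof.* For some $r$, any $r+1$ partial derivatives of $\Phi$ satisfy a nontrivial linear relation with coefficients in $\mathbb R(y)[z]$. After division by a power of $z-\rho(y)$, the coefficients do not all vanish on the graph $z=\rho(y)$. So the restrictions of the derivatives to the graph span a space of dimension at most $r$ over $\mathbb R(y)$. By the chain rule, this space contains all derivatives of $\Phi(y,\rho(y))$. ∎

For $x\in X$, consider the random walk from $u$ that takes the step $s$ with probability $w_sx^s/S(x)$. Its drift is $m(x)/S(x)$. Let $f(x)$ be the probability that it never leaves $\mathbb N^d$. With $\mathbf 1=(1,\dots,1)$, put
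$$F(x)=x^{u+\mathbf 1}f(x).$$

**Proposition 4.** *Under (H1) and (H2), $F$ restricts to a chamber function. It is D-finite if $Q$ is.*

*Proof.* Clearly $F$ is bounded on $U$. For $x\in\mathcal C$, each coordinate of the walk has positive drift and so has an almost surely finite infimum. Repeating the walk in (H2) leads arbitrarily deep into the orthant. Hence $f(x)>0$. If instead some $m_i(x)<0$, then $f(x)=0$ by the law of large numbers.

To an $n$-step path from $u$ to $v\in\mathbb Z^d$ of weight $w$, assign the monomial $w\,x^{v+\mathbf 1}t^n$. We need the following estimate.

$(*)$ *If $a\in X$ and $m_j(a)>0$, then the sum of the monomials of all paths with $v_j=-1$ converges absolutely and uniformly in a complex neighbourhood of $(a,1/S(a))$.*

These monomials do not involve $x_j$. So we may replace $x$ by the point $x'$ whose $j$th coordinate is $a_j-\delta$. For small $\delta>0$ we have $S(a')<S(a)$. The sum is dominated by $|x'|^{u+\mathbf 1}\sum_n\bigl(|t|\,S(|x'|)\bigr)^n$, which proves $(*)$.

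Let $E(x,t)$ be the sum of the monomials of the paths that first leave $\mathbb N^d$ at their last step. It is a power series, and adding one step to each walk gives
$$E=x^{u+\mathbf 1}-(1-tS)\,x^{\mathbf 1}Q .$$
At $t=1/S(x)$, the monomial of a path is $x^{u+\mathbf 1}$ times its probability. Therefore
$$F(x)=x^{u+\mathbf 1}-E(x,1/S(x))\qquad(x\in X).$$
By $(*)$, $E$ converges near $(a,1/S(a))$ for every $a\in\mathcal C$. So $F$ is analytic on $\mathcal C$. If $Q$ is D-finite, then so is $E$, and so is $F$ on $\mathcal C$ by Lemma 3.

Now let $a\in\mathcal C_i$. Write $E=E'+E''$, where $E'$ collects the paths ending with $v_i=-1$. Every other path ends with $v_j=-1$ for some $j\ne i$. By $(*)$, the function
$$\Phi(x)=x^{u+\mathbf 1}-E''(x,1/S(x))$$
is analytic near $a$. Since $E'(x,t)$ does not involve $x_i$, the function $E'(x,1/S(x))$ is $\sigma_i$-invariant. For $x\in\mathcal C$ near $a$ we have $m_i(\sigma_ix)<0$, hence $f(\sigma_ix)=0$. Subtracting the formulas for $F$ at $x$ and at $\sigma_ix$ gives
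$$F(x)=\Phi(x)-\Phi(\sigma_ix).$$
The right side is the required odd analytic extension. ∎

In Sections 4–7 we prove Theorem 2 by induction on $d$. From now on, $F$ is any D-finite chamber function.

## 4. The differential system, and dimension two

Let $\mathcal I$ be the annihilator of $F$ in the ring $\mathcal D$ of differential operators with coefficients in $\mathbb R(x)$. Put $r=\dim_{\mathbb R(x)}\mathcal D/\mathcal I<\infty$. A *solution* is a real analytic function on an open subset of $X$ that is annihilated by $\mathcal I$.

Choosing a basis of $\mathcal D/\mathcal I$ turns these equations into an integrable first-order system of size $r$ with rational coefficients. Let $P\ne0$ be a common denominator. On $X\setminus\{P=0\}$, the solutions form a local system of rank $r$. In particular, the solutions on any connected open set form a real vector space of dimension at most $r$.

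**Lemma 5.** *If $\phi$ is a solution and $g\in G$, then $\phi\circ g$ is a solution.*

*Proof.* It suffices to treat $g=\sigma_i$. For $L\in\mathcal I$, define $L'\in\mathcal D$ by $L'\phi=\bigl(L(\phi\circ\sigma_i)\bigr)\circ\sigma_i$. Near a point of $\mathcal C_i\cap U$ we have $LF_i=0$ and $F_i\circ\sigma_i=-F_i$, so $L'F_i=0$. Since $\mathcal C\cap U$ is connected, $L'\in\mathcal I$. Thus $L'\phi=0$, which means $L(\phi\circ\sigma_i)=0$. ∎

**Proof of Theorem 2 for $d=2$.** The level curves $\{S=\ell\}$, $\ell>S(p)$, are the periodic orbits of the Hamiltonian flow of $S$ with respect to $\Omega$. Both involutions reverse this flow. Let $\vartheta\in\mathbb R/2\pi\mathbb Z$ be the flow time from $\mathcal C_1$, normalized by the period and oriented into $\mathcal C$. Then $(\ell,\vartheta)$ are analytic coordinates on $X\setminus\{p\}$. For an analytic function $\theta$ on $(S(p),\infty)$, we have
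$$\mathcal C=\{0<\vartheta<\theta(\ell)\},\qquad \sigma_1:\vartheta\mapsto-\vartheta,\qquad \sigma_2:\vartheta\mapsto2\theta(\ell)-\vartheta .$$

*The function $\theta$ is constant.* Repeated reflection extends $F$ analytically to the universal cover $(S(p),c)\times\mathbb R$ of $U\setminus\{p\}$. The extension is odd and $2\theta(\ell)$-periodic in $\vartheta$. Its translates $F(\ell,\vartheta+2\pi n)$ are locally solutions. So there are constants $c_n$, not all zero, with
$$\sum_{n=0}^r c_nF(\ell,\vartheta+2\pi n)=0 .$$
The Fourier coefficient of $e^{i\pi\vartheta/\theta}$ in $F(\ell,\cdot)$ is nonzero, because $\int_0^\theta F\sin(\pi\vartheta/\theta)\,d\vartheta>0$. Hence $e^{2\pi^2i/\theta(\ell)}$ is a root of the fixed polynomial $\sum c_nz^n$. So $\theta$ is constant on $(S(p),c)$, and therefore everywhere.

*The number $\theta/\pi$ is rational.* We let $\ell\to\infty$; this limit is also used in [EHR]. In the coordinates $\xi$,
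$$\log S=\nu(\xi)+O(1),\qquad \nu(\xi)=\max_{s\in\mathcal S}s\cdot\xi .$$
Replacing $\log A_i$ and $\log C_i$ by the corresponding maxima gives $\sigma_2\sigma_1(\xi)=T(\xi)+O(1)$. Here $T$ is a positively homogeneous, piecewise linear homeomorphism that preserves $\mathbb Z^2$ and $\nu$. By (H1), the level sets of $\nu$ are bounded. So every lattice point is periodic under $T$.

Identify each convex curve $\{S=\ell\}$ in the $\xi$-plane with the circle of directions from $p$. The circle maps induced by $\sigma_2\sigma_1$ all have rotation number $\theta/\pi$, for a suitable orientation. As $\ell\to\infty$, they converge uniformly to the circle map induced by $T$, which has a periodic point. The rotation number is continuous under uniform convergence, so $\theta/\pi\in\mathbb Q$.

Thus $\sigma_2\sigma_1$ has finite order, and $G$ is finite. ∎

From now on $d\ge3$, and Theorem 2 is assumed in lower dimensions.

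## 5. The linear group is finite

**Proposition 6.** *$H$ is finite.*

*Proof.* **Case 1: $H$ is reducible.** Each root lies in a given invariant subspace or in its orthogonal complement. So the roots split into two nonempty, mutually orthogonal sets. It suffices to show that the reflections indexed by a proper subset $J\subset\{1,\dots,d\}$ generate a finite group. We may assume $|J|\ge2$.

Take a point $p'$ in the face
$$\{x\in U:\ m_j=0\text{ for }j\in J,\ \ m_k>0\text{ for }k\notin J\}.$$
Freeze the variables $x_k$, $k\notin J$, at their values at $p'$. This gives a weighted model of dimension $|J|$. It satisfies (H1), its minimum point is $p'$, and its involutions are the restrictions of the $\sigma_j$, $j\in J$.

On a small sublevel set of this slice, all $m_k$ with $k\notin J$ are positive. So $F$ restricts to a chamber function, which is D-finite by Lemma 3. By induction, the group of the slice is finite.

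Consequently, the reflections with roots $e_j$, $j\in J$, taken with respect to the Hessian at $p'$, generate a finite group. In particular the angles between these roots are rational multiples of $\pi$. The angles depend continuously on $p'$, and the face is connected and has $p$ in its closure. So they are the same at $p$, and the reflections at $p$ generate an isomorphic finite group.

**Case 2: $H$ is irreducible.** Suppose that $H$ is infinite. By a theorem of Eaton and Perlman [EP], an infinite irreducible group generated by orthogonal reflections is dense in $O(d)$.

Let
$$Z=\bigcap_{g\in G}g\bigl(X\cap\{P=0\}\bigr).$$
This set is closed and $G$-invariant. By Lemma 5, the solutions form a local system on $X\setminus Z$.

The limiting directions of $Z$ at $p$ form a closed $H$-invariant set. It is not the whole sphere, since the lowest homogeneous part of $P$ at $p$ vanishes on it. By density of $H$, it is empty. After decreasing $c$, we therefore have $Z\cap U\subseteq\{p\}$.

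Since $d\geq3$, the set $U\setminus\{p\}$ is simply connected. So $F$ extends to an analytic function $\widehat F$ on it. The identities $\widehat F\circ\sigma_i=-\widehat F$ hold near the facets, hence everywhere. Thus $\widehat F$ vanishes on every hypersurface $gM_i$. There are infinitely many of these, because the $H$-orbit of the roots is infinite.

Fix $S(p)<c_1<c_2<c$. The zero set of $\widehat F$ in the shell $\{c_1\le S\le c_2\}$ is a compact semianalytic set with empty interior. Such a set is a finite union of connected analytic submanifolds of dimension at most $d-1$ [BM]. Each $gM_i$ crosses the shell, so it meets one of these pieces in positive $(d-1)$-dimensional measure. By analyticity it contains that piece. Two of the connected hypersurfaces $gM_i$ that contain the same $(d-1)$-dimensional piece are equal. So there are only finitely many of them, a contradiction. ∎

## 6. The kernel preserves the mirrors

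We first show that real analytic continuations of $F$ stay bounded. Call an analytic function $\phi$ *tiled at $z\in U$* if, for some $h\in G$ with $h(z)\in\mathcal C$, we have $\phi=\pm F\circ h$ near $z$.

**Lemma 7.** *Let $\phi$ be analytic on a ball $O\subset U$ and tiled at some point. Then it is tiled on a dense open subset of $O$. In particular, $|\phi|\le\sup F$ on $O$.*

*Proof.* Let $\Sigma$ be the union of the sets $h(M_i\cap M_j)$ with $h\in G$ and $i\ne j$. It is a countable union of submanifolds of codimension two. The tiled points form an open set, so we can choose a tiled point $z_0\notin\Sigma$. Note that $\phi(z_0)\neq0$.

For almost every $z_1\in O$, we have $\phi(z_1)\ne0$ and the segment $[z_0,z_1]$ avoids $\Sigma$. The function $\phi$ has finitely many zeros on this segment.

Move along the segment from a point where $\phi=\pm F\circ h$. This identity of germs persists as long as the image under $h$ stays in $\mathcal C$. When the image first leaves $\mathcal C$, it lies in a facet $\mathcal C_i$. Near that point $\phi=\pm F_i\circ h$, so we are at a zero of $\phi$. Just after it, $\phi\neq0$, so the image lies in $U_i\setminus M_i$. Thus $\phi$ is tiled again, by $h$ or by $\sigma_ih$. After finitely many such crossings we reach $z_1$. ∎

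**Lemma 8.** *Fix a nontrivial homogeneous linear recurrence with constant coefficients. For all large $L$, no bounded real solution $(\alpha_n)_{n\in\mathbb Z}$ satisfies $n\alpha_n>0$ for all $0<|n|\le L$.*

*Proof.* The bounded solutions form a finite-dimensional space. If the claim fails, normalizing and passing to a limit gives a nonzero bounded solution with $n\alpha_n\ge0$ for all $n$.

A bounded solution is a finite combination of sequences $\lambda^n$ with $|\lambda|=1$. Choose $n_k\to\infty$ such that $\lambda^{n_k}\to1$ for each of these $\lambda$. Then, for every $n$,
$$\alpha_n=\lim_k\alpha_{n+n_k}\ge0\qquad\text{and}\qquad\alpha_n=\lim_k\alpha_{n-n_k}\le0 .$$
So $\alpha=0$, a contradiction. ∎

**Proposition 9.** *Every $g\in N$ satisfies $gM_i=M_i$ for all $i$.*

*Proof.* Since $N$ is a group, it suffices to prove $gM_i\subseteq M_i$. Suppose that $m_i\circ g$ does not vanish identically on $M_i$. We work in the coordinates $m$, where $g(z)=z+O(|z|^2)$.

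*Step 1: an orbit that crosses the mirror.* Let $R$ be the lowest nonzero homogeneous part of $(m_i\circ g)|_{M_i}$ at the origin, and let $k$ be its degree. Writing $z'$ for the coordinate projection of $z$ to $M_i$, we have
$$m_i(gz)=\bigl(1+O(|z|)\bigr)m_i(z)+R(z')+O(|z|^{k+1}).$$
Choose $a\in\mathcal C_i$ with $R(a)\ne0$. For each fixed $n\in\mathbb Z$, we have $g^n(\varepsilon a)=\varepsilon a+O(\varepsilon^2)$ as $\varepsilon\downarrow0$. Induction in both directions from $n=0$ gives
$$m_i\bigl(g^n(\varepsilon a)\bigr)=nR(a)\varepsilon^k+O(\varepsilon^{k+1}).\tag{1}$$

*Step 2: a fixed recurrence.* Since $(d\sigma_i)_p$ fixes $a$, the set $U_i$ contains a truncated open cone around the ray through $a$. Take a narrower and shorter convex truncated cone $K$ around this ray, such that $g^jK\subset U_i$ for $0\le j\le r$.

By Lemma 5, the $r+1$ functions $F_i\circ g^j$ are solutions on $K$. So there is a relation
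$$\sum_{j=j_0}^{j_1}c_j\,F_i\circ g^j=0\quad\text{on }K,\qquad 0\le j_0\le j_1\le r,\quad c_{j_0}c_{j_1}\neq0.\tag{2}$$
Choose $L>r$ as in Lemma 8 for the recurrence $\sum_jc_j\alpha_{n+j}=0$.

*Step 3: a bounded solution of the recurrence.* Let $O$ be the ball with centre $\varepsilon a$ and radius $\varepsilon^{3/2}$. For small $\varepsilon$, we have $g(\varepsilon a)\in O$, and $g^nO\subset K$ for $|n|\le L+r$. Put $\phi_n=(F_i\circ g^n)|_O$ for $|n|\le L$.

By (2), these functions satisfy the recurrence. Use it to extend them to a sequence $(\phi_n)_{n\in\mathbb Z}$ of analytic functions on $O$. On the nonempty open set $O\cap g^{-1}O$, the sequences $(\phi_{n+1})$ and $(\phi_n\circ g)$ satisfy the same recurrence and agree for $-L\le n<L$. Hence
$$\phi_{n+1}=\phi_n\circ g\quad\text{on }O\cap g^{-1}O,\text{ for all }n\in\mathbb Z.\tag{3}$$

The function $\phi_0$ is tiled on $O\cap\mathcal C$. If $\phi_n$ is tiled on a dense subset of $O$, then by (3) both $\phi_{n+1}$ and $\phi_{n-1}$ are tiled somewhere. By Lemma 7 and induction, $|\phi_n|\le\sup F$ for all $n$.

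So $\alpha_n=R(a)\,\phi_n(\varepsilon a)$ is a bounded solution of the recurrence. Since $F_i$ has the sign of $m_i$, formula (1) gives $n\alpha_n>0$ for $0<|n|\le L$ once $\varepsilon$ is small. This contradicts the choice of $L$. ∎

## 7. The kernel is finite

We now construct $d$ algebraically independent rational functions fixed by $N$. They come from logarithmic forms attached to the curved simplex $\mathcal C\cap U$, in the spirit of the canonical forms of Brown and Dupont [BD].

Put $m_0=c-S$ and $M_0=\{m_0=0\}\subset X$. The hypersurfaces $M_0,\dots,M_d$ are connected, and they are $N$-invariant by Proposition 9. At each point of $X$, those $m_j$ that vanish have independent differentials.

Let $D_j\subset\mathbb P^d(\mathbb C)$ be the Zariski closure of $M_j$, taken in the variables $x$. It is an irreducible hypersurface, given near $X$ by $m_j=0$. So $D=\sum_j D_j$ has simple normal crossings near $X$.

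A *stratum* is an irreducible component of an intersection of one or more of the $D_j$. Call it *visible* if it meets $X$. The visible strata are the Zariski closures of the connected components of the intersections of the $M_j$. Each $g\in N$ is biregular at every point of $X$. So it permutes the visible strata and is a local isomorphism at their generic points.

Let $\mathcal V$ be the space of rational $d$-forms $\eta$ such that, for every divisorial valuation $v$ of $\mathbb C(x)$,

* $\operatorname{ord}_v\eta\ge-1$, and
* $\operatorname{ord}_v\eta\ge0$ unless the centre of $v$ in $\mathbb P^d$ is a visible stratum.

By the preceding paragraph, $N$ acts on $\mathcal V$ by pullback. On $\mathbb P^d$, a form in $\mathcal V$ has at most simple poles, all along $D$. So $\mathcal V$ is finite-dimensional, and each $\eta\in\mathcal V$ can be written
$$\eta=\frac{a_\eta}{m_0m_1\cdots m_d}\,\Omega$$
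with $a_\eta$ a Laurent polynomial.

**Lemma 10.** *$N$ acts trivially on $\mathcal V$.*

*Proof.* Let $g\in N$. Then $g^*\Omega=\Omega$, because $g^*\Omega=\pm\Omega$ and $dg_p$ is the identity. The integral
$$\int_U|\eta/\Omega|^{1/2}\,|\Omega|$$
is finite by transversality of the $M_j$. As a function on $\mathcal V$, it is continuous, homogeneous, positive away from $0$, and $g$-invariant. So the powers of $g^*$ and of its inverse are bounded, and $g^*$ is diagonalizable.

Suppose that $g^*\eta=\lambda\eta$ with $\eta\ne0$. Write $\eta/\Omega$ as a quotient of analytic germs at $p$. Composition with $g$ does not change their lowest homogeneous parts. Hence $\lambda=1$. ∎

For $0\le k\le d$, let $z_k\in X$ be the point where $m_k>0$ and $m_j=0$ for all other $j\in\{0,\dots,d\}$. Thus $z_0=p$, and for $k\ge1$ the point $z_k$ lies on the $k$th coordinate axis.

**Lemma 11.** *There are $\eta_0,\dots,\eta_d\in\mathcal V$ such that $a_{\eta_k}(z_k)\ne0$ for all $k$, and $\eta_k$ has no pole along $D_k$ for $k\ge1$.*

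*Proof.* *A good model.* A divisor has a log resolution that is an isomorphism over its simple normal crossing locus (Szabó; see [Ko, Theorem 10.45]). Take such a resolution $Y\to\mathbb P^d$ for $D$, and regard $X$ as a subset of $Y$. The strict transforms $\widetilde D_j$ form a simple normal crossing divisor $\widetilde D$.

If a stratum of $\widetilde D$ misses $X$, blow it up and again keep only the strict transforms. This preserves simple normal crossings, changes nothing near $X$, and reduces the number of strata. So we may assume that all strata of $\widetilde D$ meet $X$.

A $d$-form on $Y$ with at most simple poles along $\widetilde D$ has order at least $-1$ at every divisorial valuation. Equality is possible only when the centre is a stratum of $\widetilde D$. This is the standard discrepancy estimate for normal crossing pairs [Ko, §2.1]. All such forms therefore belong to $\mathcal V$.

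*A nonzero residue.* Fix $k$. Let $J=\{0,\dots,d\}$ if $k=0$, and $J=\{0,\dots,d\}\setminus\{k\}$ otherwise. Put
$$\widetilde D_J=\bigcup_{j\in J}\widetilde D_j,\qquad Y^\circ=Y\setminus\widetilde D_J,\qquad \Delta=\{x\in X:m_j(x)>0\text{ for }j\in J\}.$$
The set $\Delta$ is relatively compact in $X$, and its boundary lies in $\widetilde D_J$. So it is an oriented submanifold of $Y^\circ$ of real dimension $d$, closed as a subset.

The functions $m_j$, $j\ne k$, are complex coordinates at $z_k$. The small torus $\Theta=\{|m_j|=\delta\text{ for }j\ne k\}$ around $z_k$ meets $\Delta$ transversally in exactly one point. Hence $[\Theta]\neq0$ in $H_d(Y^\circ,\mathbb Q)$.

We use three facts from Deligne [De, §§2.3, 3.2].

1. The iterated residue at $z_k$, which is $(2\pi i)^{-d}\int_\Theta$, is a morphism of mixed Hodge structures $H^d(Y^\circ)\to\mathbb Q(-d)$.
2. Morphisms of mixed Hodge structures are strict for the Hodge filtration.
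3. The $d$th step of the Hodge filtration of $H^d(Y^\circ,\mathbb C)$ is $H^0(Y,\Omega^d_Y(\log\widetilde D_J))$.

The residue morphism is nonzero, since $[\Theta]\ne0$. By strictness, it is nonzero on some form $\eta_k$ with at most simple poles along $\widetilde D_J$. A nonzero residue at $z_k$ means exactly that $a_{\eta_k}(z_k)\ne0$. ∎

**Proposition 12.** *$N$ is finite.*

*Proof.* For $1\le k\le d$, put $\psi_k=\eta_k/\eta_0=a_{\eta_k}/a_{\eta_0}$. These rational functions are $N$-invariant by Lemma 10. By Lemma 11, they are analytic near $p$, and $\psi_k$ vanishes on $M_k$. Since $a_{\eta_k}(z_k)\neq0$, the germ of $\psi_k$ at $p$ does not vanish identically on the $k$th axis. This axis lies in $M_1\cap\dots\cap M_{k-1}$.

Suppose that a nonzero polynomial vanishes at $(\psi_1,\dots,\psi_d)$. Divide it by the largest possible power of its first variable and restrict to $M_1$. This gives a nontrivial relation among $\psi_2,\dots,\psi_d$ on $M_1$ near $p$. Since $\psi_2\not\equiv0$ there, we can repeat the operation and restrict to $M_1\cap M_2$. After $d$ such steps, a nonzero constant vanishes at $p$, which is absurd.

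So $\psi_1,\dots,\psi_d$ are algebraically independent, and $\mathbb C(x)$ is a finite extension of $\mathbb C(\psi_1,\dots,\psi_d)$. The group $N$ acts faithfully by automorphisms of this extension, so it is finite. ∎

By Propositions 6 and 12, $G$ is finite. This proves Theorem 2, and with Proposition 4 it proves Theorem 1. ∎

## 8. The problem of Lin, Wang and Zhao

Let $\mathsf F_n(h,b)$ count the $n$-step Gessel walks from $(0,h)$ to $(0,b)$. These are walks in $\mathbb N^2$ with steps $\pm(0,1)$ and $\pm(1,1)$. Let $\mathsf H_n(h,b)$ count the $n$-step Gouyou-Beauchamps walks from $(h,0)$ to $(b,0)$. These are simple walks in the region $x\ge y\ge0$. Problem 5.2 of [LWZ] asks whether
$$\mathsf F=\sum_{n,h,b}\mathsf F_n(h,b)t^nx^hy^b\qquad\text{and}\qquad\mathsf H=\sum_{n,h,b}\mathsf H_n(h,b)t^nx^hy^b$$
are algebraic. Both models have finite groups, and a short separate argument settles the question.

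**Proposition 13.** *Neither $\mathsf F$ nor $\mathsf H$ is algebraic.*

*Proof.* We use the fact that the coefficients of an algebraic series, with respect to any one variable, are algebraic. Put $e_n=\mathsf H_n(0,0)$. By [GB], with $\mathrm{Cat}_n$ the Catalan numbers,
$$e_{2n}=\mathrm{Cat}_n\mathrm{Cat}_{n+2}-\mathrm{Cat}_{n+1}^2\sim\frac{24}{\pi}\,16^nn^{-5}.$$
The coefficients of an algebraic series cannot have such asymptotics with a negative integer exponent [Fl]. So $\sum e_nt^n$ is transcendental, and hence so is $\mathsf H$.

Now let $q_n(i,j)$ count Gessel walks from $(0,2)$ to $(i,j)$, with generating function $Q(x,y)$. In the coordinates $(\alpha,\beta)=(j-i,\,i+1)$, these are simple walks from $(2,1)$ in the cone $\beta>0$, $\alpha+\beta>0$. Write $\tilde q_n(\alpha,\beta)$ for their number, which is zero on the boundary. For $\alpha\ge\beta\ge0$, consider
$$\tilde q_n(\alpha,\beta)-\tilde q_n(\beta,\alpha)+\tilde q_n(-\beta,\alpha).$$
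This expression vanishes when $\beta=0$ or $\alpha=\beta$. For $\alpha>\beta>0$ it satisfies the simple walk recurrence, and at $n=0$ it is the indicator of $(2,1)$. So it counts Gouyou-Beauchamps walks from the origin, translated by $(2,1)$. Evaluating at $(2,1)$ gives
$$e_n=q_n(0,2)-q_n(1,2)+q_n(1,0).$$
Hence $Q(x,y)$ is transcendental.

With $S=y+y^{-1}+xy+(xy)^{-1}$, we have
$$xy(1-tS)Q(x,y)=xy^3-tQ(0,y)-t(1+x)Q(x,0)+tQ(0,0).$$
Suppose that $\mathsf F$ is algebraic. Then so is $Q(0,y)=[x^2]\mathsf F$. Substituting the algebraic root $y=t(1+1/x)+O(t^2)$ of $1-tS$ shows that $Q(x,0)$ is algebraic. The equation then makes $Q(x,y)$ algebraic, a contradiction. ∎

## References

* [BBKM] A. Bostan, M. Bousquet-Mélou, M. Kauers, S. Melczer, On 3-dimensional lattice walks confined to the positive octant, *Ann. Comb.* 20 (2016).
* [BD] F. Brown, C. Dupont, Positive geometries and canonical forms via mixed Hodge theory, 2025.
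* [BK] A. Bostan, M. Kauers, The complete generating function for Gessel walks is algebraic, *Proc. Amer. Math. Soc.* 138 (2010).
* [BKY] A. Bacher, M. Kauers, R. Yatchak, Continued classification of 3D lattice models in the positive octant, FPSAC 2016, arXiv:1511.05763.
* [BM] E. Bierstone, P. Milman, Semianalytic and subanalytic sets, *Publ. Math. IHÉS* 67 (1988).
* [BMM] M. Bousquet-Mélou, M. Mishna, Walks with small steps in the quarter plane, *Contemp. Math.* 520 (2010).
* [BPRT] B. Bogosel, V. Perrollaz, K. Raschel, A. Trotignon, 3D positive lattice walks and spherical triangles, arXiv:1804.06245.
* [BRS] A. Bostan, K. Raschel, B. Salvy, Non-D-finite excursions in the quarter plane, *J. Combin. Theory Ser. A* 121 (2014).
* [De] P. Deligne, Théorie de Hodge II, *Publ. Math. IHÉS* 40 (1971).
* [DER] T. Dreyfus, A. Elvey Price, K. Raschel, Enumeration of weighted quadrant walks: criteria for algebraicity and D-finiteness, arXiv:2409.12806.
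* [DHW] D. K. Du, Q.-H. Hou, R.-H. Wang, Infinite orders and non-D-finite property of 3-dimensional lattice walks, *Electron. J. Combin.* 23 (2016), P3.38.
* [EHR] A. Elvey Price, E. Humbert, K. Raschel, On the finiteness of the group associated with weighted walks in multidimensional orthants, arXiv:2512.24027.
* [EP] M. L. Eaton, M. D. Perlman, Generating O(n) with reflections, *Pacific J. Math.* 73 (1977).
* [Fl] P. Flajolet, Analytic models and ambiguity of context-free languages, *Theoret. Comput. Sci.* 49 (1987).
* [GB] D. Gouyou-Beauchamps, Chemins sous-diagonaux et tableaux de Young, *Lecture Notes in Math.* 1234 (1986).
* [Ge] I. M. Gessel, A probabilistic method for lattice path enumeration, *J. Statist. Plann. Inference* 14 (1986).
* [GHR] L. Gohier, E. Humbert, K. Raschel, Enumeration of walks in multidimensional orthants and reflection groups, 2025.
* [Ha] C. Hardouin, On the D-finiteness of generating functions counting small steps walks in the quadrant, arXiv:2509.22464.
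* [Ko] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge University Press, 2013.
* [KR] I. Kurkova, K. Raschel, On the functions counting walks with small steps in the quarter plane, *Publ. Math. IHÉS* 116 (2012).
* [KW] M. Kauers, R.-H. Wang, Lattice walks in the octant with infinite associated groups, arXiv:1703.05057.
* [LWZ] Z. Lin, D. G. L. Wang, T. Zhao, A decomposition of ballot permutations, pattern avoidance and Gessel walks, arXiv:2103.04599.
* [MM] S. Melczer, M. Mishna, Singularity analysis via the iterated kernel method, *Combin. Probab. Comput.* 23 (2014).
* [MR] M. Mishna, A. Rechnitzer, Two non-holonomic lattice walks in the quarter plane, *Theoret. Comput. Sci.* 410 (2009).
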